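\documentclass{amsart}

\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HHH}{\mathcal{H}}
\newcommand{\dual}{^{\vee}}
\newcommand{\sperp}{^{\perp}}
\newcommand{\inv}{^{-1}}
\newcommand{\OG}{\mathrm{O}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\tO}{\widetilde{\mathrm{O}}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\colim}{\operatorname*{colim}}
\newcommand{\intf}[1]{\langle #1\rangle}

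\begin{document}

\title[Generators and relations for $K3$ and Enriques surfaces]
{Generators and relations for automorphism groups of $K3$ and Enriques surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the symplectic automorphism group of every complex projective $K3$ surface is, up to index at most $2$, the amalgam of the corresponding groups of its deformations of Picard number at most $8$. The deformations of Picard number $2$ already supply generators. The proof rests on a connectivity theorem for congruence subgroups of orthogonal groups of hyperbolic lattices, which also applies to generic Enriques surfaces.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}
The Torelli theorem translates questions about automorphisms of a complex projective $K3$ surface $X$ into questions about its N\'eron--Severi lattice $S_X$. Sterk~\cite{Sterk} used it to prove that $\Aut(X)$ is finitely generated. For a given surface, one can look for generators and relations by Borcherds' method~\cite{Borcherds, Shimada}, which Brandhorst and Shimada~\cite{BS} adapted to Enriques surfaces. That method treats one lattice at a time, and the computation is often too large to be carried out. In this paper we describe generators and relations in a way that is valid for all $K3$ surfaces at once.

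All lattices below are even and non-degenerate. A lattice $L$ is \emph{hyperbolic} if its signature is $(1,r-1)$ with $r\ge 2$. For such $L$, let $G(L)$ be the group of isometries that have determinant $1$, preserve a positive cone, and act trivially on $L\dual/L$. Let $W^+(L)\subset G(L)$ consist of the products of an even number of reflections in $(-2)$-vectors. We write $\HHH_m(L)$ for the set of primitive hyperbolic sublattices of $L$ of rank $\le m$. An inclusion $M\subset M'$ of such sublattices gives an inclusion $G(M)\subset G(M')$, by extension by the identity on $M\sperp$.

By the Torelli theorem (see~\cite[Chapter 15]{Huybrechts}), the group
\[
\Aut^+(X):=G(S_X)/W^+(S_X)
\]
is a subgroup of finite index of $\Aut(X)$. It is the group of \emph{all} symplectic automorphisms if $X$ contains a smooth rational curve, which is automatic when $\rank S_X\ge 12$. Otherwise it consists of the symplectic automorphisms of determinant $1$ on $S_X$.

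For $M\in\HHH_m(S_X)$, let $X_M$ be a very general small deformation of $X$ on which the classes in $M$ remain algebraic. Then $X_M$ is projective, and its N\'eron--Severi lattice is $M$. For $M\subset M'\subset S_X$, we obtain \emph{specialization homomorphisms}
\[
\Aut^+(X_M)\to\Aut^+(X_{M'})\to\Aut^+(X).
\]
They send an automorphism to its limit on the special fiber (Remark~\ref{rem:limit}). The \emph{amalgam}, or colimit, of a system of groups is their free product modulo the identifications given by the maps of the system. The first main result is the following.

\begin{theorem}\label{thm:K3}
Let $X$ be a complex projective $K3$ surface of Picard number $\ge 2$. Then specialization induces an isomorphism
\[
\colim_{M\in\HHH_8(S_X)}\Aut^+(X_M)\;\xrightarrow{\ \sim\ }\;\Aut^+(X).
\]
Moreover, $\Aut^+(X)$ is generated by the images of the $\Aut^+(X_M)$ with $\rank M=2$.
\end{theorem}

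Thus the generators come from Picard number $2$, and every relation among them follows from relations that hold on surfaces of Picard number $\le 8$. When $\rank M=2$, the group $\Aut^+(X_M)$ is trivial or infinite cyclic, and it is determined by a Pell equation~\cite{GLP, HKL}. A classical example is the square of Cayley's automorphism of a determinantal quartic~\cite{FGGL}.

\begin{definition}
The \emph{support} of an isometry $g$ of $L$ is $\supp g:=(g-1)(L\otimes\Q)$. We call $g$ a \emph{rotation} if $\det g=1$ and $\dim\supp g\le 2$. A rotation is \emph{hyperbolic} if its support is a plane of signature $(1,1)$.
\end{definition}

Theorem~\ref{thm:K3} is deduced from a statement about lattices of arbitrary rank.

\begin{theorem}\label{thm:lattice}
For every hyperbolic lattice $L$, the group $G(L)$ is generated by hyperbolic rotations, and it is the amalgam of the groups $G(M)$ with $M\in\HHH_8(L)$.
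\end{theorem}

Let $L_{10}$ be the unimodular hyperbolic lattice of rank $10$. The lattice $L_{10}(2)$ studied in~\cite{BS} gives the following.

\begin{corollary}\label{cor:Enriques}
Let $Y$ be a generic complex Enriques surface, with numerical lattice $S_Y\cong L_{10}$. Then $\Aut(Y)$ is generated by automorphisms whose characteristic polynomials on $S_Y$ have the form $(t^2-\tau t+1)(t-1)^8$ with $\tau>2$. It is the amalgam of its subgroups $\{g\mid \supp g\subset M\otimes\Q\}$, where $M\in\HHH_8(S_Y)$.
\end{corollary}

More can be said about the torsion-free normal subgroup of finite index
\[
\Gamma(L):=\{g\in G(L)\mid (g-1)L\dual\subset 8L\}.
\]

\begin{definition}
For a finite subset $\sigma=\{g_0,\dots,g_j\}$ of $\Gamma(L)$, we put
\[
\supp\sigma:=\sum_{i}\supp(g_ig_0\inv)=\sum_{i,i'}(g_i-g_{i'})(L\otimes\Q).
\]
Let $E_m(L)$ be the simplicial complex with vertex set $\Gamma(L)$ whose simplices are the subsets $\sigma$ with $\dim\supp\sigma\le m$.
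\end{definition}

The second main result controls generators, relations and all higher syzygies. The bound in (2) does not depend on $L$.

\begin{theorem}\label{thm:connected}
Let $L$ be a hyperbolic lattice.
\begin{enumerate}[\rm (1)]
\item Every $g\in\Gamma(L)$ is a product of $\frac12\dim\supp g$ rotations in $\Gamma(L)$ whose supports lie in $\supp g$. All of them but at most one can be taken to be hyperbolic.
\item The complex $E_m(L)$ is $k$-connected if $m\ge (k+1)(k+4)/2$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor:five}
\textup{(1)} The group $\Gamma(L)$ is the amalgam of the groups $\Gamma(M)$ with $M\in\HHH_5(L)$.

\textup{(2)} An automorphism of a complex projective $K3$ surface $X$ that is trivial on $H^2(X,\Z/8\Z)$ is a product of at most $\frac12\rank S_X+1\le 11$ specializations from Picard number $2$.
\end{corollary}

The group $\Gamma(L)$ is the fundamental group of a hyperbolic manifold of dimension $\rank L-1$. Corollary~\ref{cor:five}\,(1) recovers it from immersed totally geodesic submanifolds of dimension $\le 4$.

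The Picard number $2$ in Theorem~\ref{thm:K3} is optimal, since a surface of Picard number $1$ has no non-trivial symplectic automorphism. The number of factors in Theorem~\ref{thm:connected}\,(1) is also optimal. We do not know whether the numbers $8$ and $5$ are. Our presentations are in general infinite, so they do not replace Borcherds' method when a finite list of generators is wanted.

We compare these results with earlier work. Theorem~\ref{thm:connected}\,(1) is an integral analogue of the theorems of Cartan--Dieudonn\'e and Scherk~\cite{Scherk} on orthogonal groups over a field. Kneser~\cite{Kneser1981} proved generation theorems by integral reflections for lattices of real Witt index $\ge 2$. Li, Yu and Zhang~\cite{LYZ} and Chen and Li~\cite{CL} extended them to Mukai lattices, and so decomposed the cohomological actions of derived autoequivalences of $K3$ surfaces. These results use the congruence subgroup property, which is not available for hyperbolic lattices.

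As in those papers, we pass from a congruence subgroup to the whole group by a local argument. The proof of Theorem~\ref{thm:connected}\,(2) is modeled on the general position arguments of homological stability~\cite{vdK}. Lefschetz properties for the \emph{rational cohomology} of congruence hyperbolic manifolds were obtained by Bergeron and Clozel~\cite{BC} by automorphic methods.

\medskip
\noindent{\bf Notation.}
Isometries act from the left, and $q(x):=\intf{x,x}/2$. We put $L_p:=L\otimes\Z_p$. The reflection in $e$ is denoted by $s_e$, and the spinor norm $\theta$ is normalized by $\theta(s_e)=q(e)$. For a lattice $L$ over $\Z$ or $\Z_p$, we put
\[
\tO(L):=\{g\in\OG(L)\mid (g-1)L\dual\subset L\}.
\]
Over $\Z_p$ we also put $S(L):=\tO(L)\cap\SO(L)$ and $S'(L):=S(L)\cap\ker\theta$. Over $\Z_2$ we put $S(L,8):=\{g\in S(L)\mid (g-1)L\dual\subset 8L\}$.

\section{Proof of Theorems~\ref{thm:K3},~\ref{thm:lattice}~and~\ref{thm:connected}}\label{sec:proof}

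\subsection{Elementary rotations}\label{subsec:elementary}
Let $L$ be a lattice over $R=\Z$ or $\Z_p$. The support of an isometry is the orthogonal complement of its fixed space, and we have
\[
\supp(gh)\subset\supp g+\supp h,\qquad \det g=(-1)^{\dim\supp g}.
\]
In particular, an isometry of determinant $1$ with $\dim\supp g\le 3$ is a rotation. If $K\subset L$ is a primitive sublattice, then the projection $L\dual\to K\dual$ is surjective. Hence $\tO(K)$ is identified with the group of elements of $\tO(L)$ supported in $K\otimes\Q$. The same holds for the other groups defined above.

For $\alpha\in R$ and $x,y\in L$, the element $\alpha+xy$ of the Clifford algebra of $(L,q)$ has norm
\[
\nu=(\alpha+xy)(\alpha+yx)=\alpha^2+\alpha\intf{x,y}+q(x)q(y).
\]
Suppose that $\nu\in R^\times$. Since $xyz-zxy=\intf{y,z}x-\intf{x,z}y$, conjugation by $\alpha+xy$ is the isometry
\begin{equation}\label{eq:rot}
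z\mapsto z+\nu\inv\Bigl(\intf{y,z}\bigl((\alpha+\intf{x,y})x-q(x)y\bigr)-\intf{x,z}\bigl(\alpha y+q(y)x\bigr)\Bigr).
\end{equation}
We denote it by $[\alpha,x,y]$ and call it an \emph{elementary rotation}. It lies in $\tO(L)$, has determinant $1$ and spinor norm $\nu$, and is supported in the span of $x$ and $y$. If $x\in 8L$, then $([\alpha,x,y]-1)L\dual\subset 8L$. Over $\Z_2$, its class modulo $S(L,8)$ depends only on $\alpha$, $x$, $y$ modulo $8$.

Let $v\in L\dual$ and $w\in\tO(L)v$. We put $a:=w-v\in L$ and $n:=q(a)=-\intf{a,v}$, and consider the quadratic form
\begin{equation}\label{eq:Phi}
\Phi_{v,w}(y):=\intf{y,v}\intf{y,w}+n\,q(y)\qquad (y\in L).
\end{equation}
It is the norm of $\intf{y,v}+ay$. Substituting $z=v$ in~\eqref{eq:rot}, we obtain the fact on which the whole proof is based:
\begin{equation}\label{eq:move}
\text{if $\Phi_{v,w}(y)\in R^\times$, then $[\intf{y,v},\,w-v,\,y]$ maps $v$ to $w$.}
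\end{equation}

Suppose that $R=\Z_p$ and $\rank L\ge 2$. We call a primitive vector $v\in L\dual$ \emph{regular} if $q(v)\ne 0$ and either $q(L)\subset p\Z_p$ or $q$ takes a unit value on $L\cap v\sperp$. Regular vectors exist: if $q(e)$ is a unit for some $e\in L$, we take $v$ in $e\sperp$.

\begin{lemma}\label{lem:local}
Let $L$ be a $\Z_p$-lattice.
\begin{enumerate}[\rm (1)]
\item If $v$ is regular and $w\in\tO(L)v$, then $\Phi_{v,w}$ takes a unit value.
\item The group $S(L)$ is generated by elementary rotations. If $q(L)\subset p\Z_p$, then $\tO(L)=S(L)$.
\item If $p=2$, then $S(L,8)$ is generated by the elementary rotations that it contains, and $S(L,8)\subset S'(L)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) If $n$ is a unit, we use the equality $\Phi_{v,w}=nq$ on $v\sperp$. Otherwise $\Phi_{v,w}$ is, modulo $p$, a product of two non-zero linear forms, and a vector space is not a union of two hyperplanes.

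(2) Let $g\in\tO(L)$, and let $v$ be regular. By (1) and~\eqref{eq:move}, there is an elementary rotation $h$ with $h\inv g\in\tO(L\cap v\sperp)$. Repeating this, we arrive at a lattice $\Z_pe$ of rank $1$. Finally, $-1\in\tO(\Z_pe)$ holds only if $q(e)$ is a unit.

(3) If $g\in S(L,8)$, then $a\in 8L$ at each step. Hence $h\in S(L,8)$, and its norm is a square modulo $8$.
\end{proof}

Now let $L$ be a hyperbolic $\Z$-lattice. An isometry of determinant $1$ preserves the positive cone if and only if its spinor norm is positive. By Lemma~\ref{lem:local}\,(2), the spinor norm of $g\in G(L)$ has even order at every prime. Therefore
\begin{equation}\label{eq:spinor}
G(L)=\tO(L)\cap\SO(L)\cap\ker\theta.
\end{equation}

An element $g\in G(L)$ is called \emph{loxodromic} if it has a real eigenvalue $\lambda>1$. The eigenvectors for $\lambda^{\pm1}$ then span a real plane of signature $(1,1)$, so $\supp g$ is hyperbolic. If $g$ is not loxodromic, its eigenvalues are roots of unity. If moreover $g\equiv 1\bmod 8$, then $g$ is unipotent, and a unipotent element of $\OG(1,r-1)$ is a rotation. Thus:
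\begin{equation}\label{eq:dichotomy}
\text{every element of $\Gamma(L)$ is loxodromic or a rotation.}
\end{equation}

\begin{lemma}\label{lem:two}
If $\rank L\ge 3$, then every rotation $g\in G(L)$ is a product of two hyperbolic rotations in $G(L)$.
\end{lemma}

\begin{proof}
Choose $M\in\HHH_3(L)$ of rank $3$ with $g\in G(M)$. Since $G(M)$ is a Fuchsian group of finite covolume, it contains a loxodromic element $h$ whose isotropic eigenvectors $e_{\pm}$ satisfy $\intf{ge_+,e_-}\ne 0$. Then the trace of $h^jg$ is unbounded as $j\to\infty$. For large $j$, both $h^{-j}$ and $h^jg$ are hyperbolic rotations.
\end{proof}

\subsection{Strong approximation}\label{subsec:SA}
By~\eqref{eq:spinor}, the strong approximation theorem for spin groups~\cite[104:4]{OMeara} gives the following.

\begin{theorem}\label{thm:SA}
If $M$ is a hyperbolic lattice of rank $\ge 3$, then $G(M)$ is dense in $\prod_pS'(M_p)$. \qed
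\end{theorem}

We also need a classical local-global principle.

\begin{proposition}\label{prop:represent}
Let $\Phi$ be a non-degenerate indefinite integral quadratic form on a free $\Z$-module $K$ that represents $1$ over every $\Z_p$. Suppose that $\rank K\ge 4$, or that $\rank K=3$ and $\ord_\ell\det\Phi=1$ for some odd prime $\ell$. Then $\Phi$ represents $1$ over $\Z$.
\end{proposition}

\begin{proof}
The first case is~\cite[Chapter 9, Theorem 1.5]{Cassels}. The second is contained in the theory of spinor exceptions~\cite{Kneser1961}; we recall the argument.

By the theorems of Hasse--Minkowski and Witt, there are $b\in K\otimes\Q$ with $\Phi(b)=1$ and $\varphi_p\in\SO(K\otimes\Q_p)$, almost all trivial, with $\varphi_pb\in K_p$. The spinor norms of the stabilizer of $b$ at $p$ are the local norms from $\Q(\sqrt{\delta})$, where $\delta=-\det(b\sperp)$. This field is ramified at $\ell$. Since $K_\ell$ has a unimodular summand of rank $2$, every unit is a spinor norm of $\SO(K_\ell)$. After changing $\varphi_\ell$, we may therefore assume that the product of the Hilbert symbols $(\theta(\varphi_p),\delta)_p$ over all primes $p$ is $1$.

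Then some positive $c\in\Q$ has the same symbols, and $c=\theta(\sigma)$ for some $\sigma\in\SO(K\otimes\Q)$; see~\cite[71:19 and 101:8]{OMeara}. We replace $b$ by $\sigma b$ and $\varphi_p$ by $\varphi_p\sigma\inv$. Using the stabilizer of $b$, we can now arrange $\theta(\varphi_p)=1$ for all $p$, with $\varphi_p=1$ whenever $b\in K_p$. Strong approximation gives $\varphi\in\SO(K\otimes\Q)$ with $\varphi\varphi_p\inv\in\SO(K_p)$ for all $p$. Then $\varphi b\in K$.
\end{proof}

\subsection{Moving a vector by one rotation}\label{subsec:move}
In this subsection, $L$ is a hyperbolic lattice of rank $r\ge 4$, and $\Gamma:=\Gamma(L)$. A prime is \emph{bad} if it divides $2\det L$, and \emph{good} otherwise. Note that $q$ takes $p$-integral values on $L\dual$ when $p$ is good.

\begin{definition}
A vector $v\in L\dual$ is \emph{admissible} if
\begin{enumerate}[(a)]
\item $q(v)<0$,
\item $v\notin 2L\dual$, and $v\notin L+pL\dual$ for each odd bad prime $p$, and
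\item $\ord_\ell q(v)=1$ for some good prime $\ell$.
\end{enumerate}
A vector $w\in\Gamma v$ is \emph{linked} to $v$ if no good prime divides both $q(v)$ and $q(w-v)$.
\end{definition}

Conditions (b) and (c) can be achieved by congruences, and (a) defines a non-empty open cone. Hence admissible vectors exist. They are permuted by $\Gamma$.

\begin{proposition}\label{prop:move}
If $v$ is admissible and $w$ is linked to $v$, then some rotation in $\Gamma$ maps $v$ to $w$.
\end{proposition}

\begin{proof}
We use the notation of~\eqref{eq:Phi} and write $\Phi:=\Phi_{v,w}$. We have $a\in 8L$. By~\eqref{eq:move} and~\eqref{eq:spinor}, it is enough to solve $\Phi(y)=1$ in $L$.

Since $\ell\nmid n$, we have $n\ne 0$. The map $b(y):=\intf{y,v}a+ny$ has kernel $\Q a$ and image $v\sperp$, and it satisfies $q(b(y))=n\Phi(y)$. By (a), the space $v\sperp$ is hyperbolic. Hence $\Phi$ induces a non-degenerate indefinite form on $K:=L/(L\cap\Q a)$, which has rank $r-1$. Since $\intf{a,v}=-n$ is a unit at $\ell$, we have $(K_\ell,\Phi)\cong(L_\ell\cap v\sperp,nq)$. Thus $\ord_\ell\det\Phi=1$ by (c).

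By Proposition~\ref{prop:represent}, it remains to show that $\Phi$ represents the square of a unit over each $\Z_p$.
\begin{itemize}
\item Let $p=2$. Choose $y$ with $\intf{y,v}$ odd. Then $\Phi(y)\equiv\intf{y,v}^2\bmod 8$.
\item Let $p$ be odd and bad. The dual of $L\cap pL\dual$ is $L\dual+p\inv L$. By (b), there is $y\in L\cap pL\dual$ with $p\nmid\intf{y,v}$. Then $p$ divides $\intf{y,a}$ and $q(y)$, so $\Phi(y)\equiv\intf{y,v}^2\bmod p$.
\item Let $p$ be good with $p\nmid n$. On $L\cap v\sperp$, the form $\Phi=nq$ has rank $\ge r-2\ge 2$ modulo $p$. Hence it represents $1$ modulo $p$.
\item Let $p$ be good with $p\mid n$. Then $q(v)$ is a unit, and $\Phi(y)\equiv\intf{y,v}\intf{y,w}$. This represents $1$ if $v$ and $w$ are independent modulo $p$. If $w\equiv\mu v$, then $0\equiv n\equiv(\mu-1)^2q(v)$, so $\mu\equiv 1$ and again $1$ is represented.\qedhere
\end{itemize}
\end{proof}

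The next two lemmas provide linked pairs.

\begin{lemma}\label{lem:one}
If $g\in\Gamma$ has support $L\otimes\Q$, then there is an admissible vector $v$ such that $gv$ is linked to $v$ and $q(gv-v)>0$.
\end{lemma}

\begin{proof}
By~\eqref{eq:dichotomy}, $g$ is loxodromic. Put $q_g(v):=q(gv-v)=2q(v)-\intf{gv,v}$. On the plane spanned by the eigenvectors for $\lambda^{\pm 1}$, we have $q_g=(2-\lambda-\lambda\inv)q$, with a negative factor. On its orthogonal complement, both $q$ and $q_g$ are negative-definite. Hence $q_g$ is not a multiple of $q$, and there is $v_0\in L\dual$ with $q(v_0)<0<q_g(v_0)$. As $q$ is irreducible, the variety $q=q_g=0$ has codimension $2$.

We choose $v_1\in L\dual$ satisfying (b) such that no good prime divides both $q(v_0)$ and $q(v_1)$. These are congruence conditions, so we can also impose the non-empty Zariski open condition that
\[
f(t):=q(v_1+tv_0)\quad\text{and}\quad f_g(t):=q_g(v_1+tv_0)
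\]
are coprime and that $f$ is separable. The set $\Sigma$ of good primes that divide both $f(t)$ and $f_g(t)$ for some $t\in\Z$ is then finite. For $p\in\Sigma$, the reduction of $f$ is a non-zero polynomial of degree $\le 2<p$, so it has a non-zero value.

Take a good prime $\ell\notin\Sigma$ modulo which $f$ has a simple root. Let $t$ be a large integer, divisible by all bad primes, such that $\ord_\ell f(t)=1$ and $p\nmid f(t)$ for all $p\in\Sigma$. Then $v:=v_1+tv_0$ has the required properties.
\end{proof}

\begin{lemma}\label{lem:many}
For any $g_1,\dots,g_s\in\Gamma$, there are an admissible vector $v$ and a vector $u\in\Gamma v$ that is linked to every $g_iv$.
\end{lemma}

\begin{proof}
For a good prime $p$, the number of isotropic vectors in $L/pL$ is of order $p^{r-1}$, and a hyperplane contains $O(p^{r-2})$ of them. So there is $B$ such that, for $p>B$, they are not covered by $s$ hyperplanes.

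Choose an admissible $v$ such that no good prime $\le B$ divides $q(v)$. Dividing $v$ by an integer, we may assume that it is primitive. For each good prime $p$ dividing $q(v)$, the group $S'(L_p)$ is transitive on the non-zero isotropic vectors of $L/pL$, because $r\ge 4$. By Theorem~\ref{thm:SA}, there is $u\in\Gamma v$ with $p\nmid\intf{u,g_iv}$ for all these $p$ and all $i$. Since $q(u-g_iv)=2q(v)-\intf{u,g_iv}$, the vector $u$ is linked to $g_iv$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:connected}}\label{subsec:connected}
(1) We argue by induction on the even number $r:=\dim\supp g$, and may assume $r\ge 4$. By~\eqref{eq:dichotomy}, we can replace $L$ by the hyperbolic lattice $L\cap\supp g$. Take $v$ as in Lemma~\ref{lem:one}. Proposition~\ref{prop:move} gives a rotation $h\in\Gamma(L)$ with $hv=gv$. It is hyperbolic, because its support contains the positive vector $gv-v$. The element $h\inv g$ fixes $v$, so its support has dimension $<r$. This dimension is even and at least $r-2$, so it equals $r-2$.

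(2) For any subspace $T\subset L\otimes\Q$, let $\Gamma_T$ be the group of elements of $\Gamma(L)$ supported in $T$. Let $E_m(T)$ be the full subcomplex of $E_m(L)$ on $\Gamma_T$. Right translation does not change the support of a simplex. Hence the full subcomplex on a coset $\Gamma_Tg$ is isomorphic to $E_m(T)$.

We put $c(k):=(k+1)(k+4)/2$, so that $c(-1)=0$ and $c(k)=c(k-1)+k+2$. We prove that $E_m(T)$ is $k$-connected for all $T$ and all $m\ge c(k)$. The proof is by induction on $k$ and, for fixed $k$, on $\dim T$. For $k=-1$, the claim only says that $E_m(T)$ is non-empty. Let $k\ge 0$, and put $m_0:=c(k-1)$. We have to contract a simplicial map $f$ from a triangulated $k$-sphere to $E_m(T)$.

{\it Step 1: we may assume that $f$ takes values in $E_{m_0}(T)$.}
For a simplex $\tau$ of the sphere, consider the coset $C(\tau):=\Gamma_{\supp f(\tau)}\,g$, where $g$ is any vertex of $f(\tau)$. It contains $f(\tau)$ and increases with $\tau$. Every finite subset of $C(\tau)$ is a simplex of $E_m(T)$, so $C(\tau)$ spans a contractible subcomplex of $E_m(T)$. By induction on $k$, it spans a $(k-1)$-connected subcomplex of $E_{m_0}(T)$.

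We can therefore construct, skeleton by skeleton, a map from the sphere to $E_{m_0}(T)$ that sends each $\tau$ into the latter subcomplex. It is homotopic to $f$ in $E_m(T)$, since both maps are carried by the former subcomplexes. We replace $f$ by a simplicial approximation of this map.

{\it Step 2: contraction.}
Suppose that $\dim T\le 3$ or that $T$ is not hyperbolic. Then $\Gamma_T$ consists of rotations, by~\eqref{eq:dichotomy} in the second case. Hence the cone over the image of $f$ with vertex $1$ lies in $E_{m_0+2}(T)\subset E_m(T)$.

Suppose now that $T$ is hyperbolic of dimension $\ge 4$. Let $g_1,\dots,g_s$ be the vertices in the image of $f$. We apply Lemma~\ref{lem:many} and Proposition~\ref{prop:move} to $L\cap T$. We obtain vectors $v,u\in T$ and rotations $h_i\in\Gamma_T$ with
\[
h_ig_iv=u\ne g_iv\qquad(i=1,\dots,s).
\]
Let $\sigma=\{g_i\mid i\in I\}$ be a simplex in the image of $f$, so that $|I|\le k+1$. The plane $\supp h_i$ contains $u-g_iv$, and these vectors for $i\in I$ are congruent to each other modulo $\supp\sigma$. Therefore
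\[
\dim\supp\{g_i,\ h_ig_i\mid i\in I\}\le m_0+1+(k+1)=c(k)\le m.
\]
So $f$ is contiguous in $E_m(T)$, and hence homotopic, to the simplicial map obtained by replacing each $g_i$ by $h_ig_i$. All the $h_ig_i$ map $v$ to $u$, so they lie in one coset of $\Gamma_{T\cap u\sperp}$. By induction on $\dim T$, the new map is null-homotopic.
\qed

\begin{proof}[Proof of Corollary~\ref{cor:five}]
(1) Let $\Delta$ be the amalgam. An element $h\ne 1$ of $\Gamma(L)$ with $\dim\supp h\le 5$ lies in some $\Gamma(M)$ with $M\in\HHH_5(L)$. We claim that its image $\hat h\in\Delta$ does not depend on $M$. This is clear if $\supp h$ is hyperbolic. Otherwise $h$ is a rotation. Given two choices $M$ and $M'$, we take positive vectors $x\in M$ and $x'\in M'$. The hyperbolic spaces $\supp h+\Q x$ and $\supp h+\Q x'$ have a sum of dimension $\le 4$, which proves the claim.

We label the edge of $E_5(L)$ from $g$ to $hg$ by $\hat h$. By~\eqref{eq:dichotomy}, the support of a triangle is hyperbolic or has dimension $\le 4$. In both cases it lies in $M\otimes\Q$ for some $M\in\HHH_5(L)$, so the labels around the triangle multiply to $1$. Since $E_5(L)$ is simply connected, there is a map $\iota\colon\Gamma(L)\to\Delta$ with $\iota(1)=1$ and $\iota(hg)=\hat h\,\iota(g)$ for all edges. By Theorem~\ref{thm:connected}\,(1), both $\Gamma(L)$ and $\Delta$ are generated by rotations. Hence $\iota$ is a homomorphism inverse to $\Delta\to\Gamma(L)$.

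(2) The automorphism has finite order on the transcendental lattice and is $\equiv 1\bmod 8$, so it is trivial there. Its action on $S_X$ therefore lies in $\Gamma(S_X)$. Now apply Theorem~\ref{thm:connected}\,(1) and Lemma~\ref{lem:two}.
\end{proof}

\subsection{Lattices over $\Z_2$}\label{subsec:dyadic}
To pass from $\Gamma(L)$ to $G(L)$, we need generators and relations at the prime $2$. In this subsection, $L$ is a $\Z_2$-lattice and $S:=S(L)$.

Let $T\subset L$ be a submodule generated by at most three vectors, possibly degenerate. Every element of $\bigwedge^2T$ is decomposable, so every element of the even Clifford algebra of $T$ has the form $\alpha+xy$. Hence the elementary rotations $[\alpha,x,y]$ with $x,y\in T$ form a group, which we denote by $S_T$.

\begin{proposition}\label{prop:gen2}
The group $S'(L)$ is generated by the elementary rotations that it contains. Moreover, $\theta(S)=\theta(S_T)$ for some $T$ as above.
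\end{proposition}

\begin{proof}
Let $N$ be the subgroup generated by the elementary rotations in $S'(L)$. It is normal in $\tO(L)$. Let $A_T$ be the image of $S_T$ in $S/N$; we write $A_{x,y,z}$ when $T$ is generated by $x,y,z$. Since $S_T$ consists of elementary rotations, $\theta$ is injective on $A_T$. It is therefore enough to prove that $S/N=A_T$ for some $T$.

We will use two ways of rewriting an elementary rotation $[\alpha,x,y]$. Call a vector $e$ \emph{odd} if $q(e)$ is odd.
\begin{enumerate}[(i)]
\item If $x$ is odd, then $\alpha+xy=x\,(y+\alpha x/q(x))$. So $[\alpha,x,y]$ is a product of two reflections in odd vectors. The same holds if $y$ is odd.
\item If $x$ is not odd, then $\alpha$ is a unit, and we may rescale so that $\alpha=1$. Let $z\in L$ be such that the norm $\nu$ of $1+xz$ is a unit. The identity $(1+zx)(1+xy)=\nu+(x+q(x)z)(y-z)$ gives
\[
[1,x,y]=[1,x,z]\cdot[\nu,\;x+q(x)z,\;y-z].
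\]
\end{enumerate}
By Lemma~\ref{lem:local}, $S$ is generated by elementary rotations. The following three cases cover all lattices.

{\it Case 1: $\intf{L,L}\subset 4\Z_2$.}
There are no odd vectors. The norm of $1+xy$ is $1+4\psi(x,y)$ modulo $8$, where
\[
\psi(x,y):=\bigl(\intf{x,y}+q(x)q(y)\bigr)/4\bmod 2
\]
is bilinear. If $\psi(x,y)=0$, then $[1,x,y]\in N$. If $\psi(x,y)=\psi(x',y')=1$, choose $z$ with $\psi(x,z)=\psi(x',z)=1$. In the sequence
\[
[1,x,y],\quad[1,x,z],\quad[1,x',z],\quad[1,x',y'],
\]
consecutive terms lie in a common $S_T$ and have the same spinor norm. Hence all four are congruent modulo $N$, and $S/N$ is trivial or equal to $A_{x,y}$.

{\it Case 2: $\intf{L,L}=2^s\Z_2$ and $q(L)\subset 2^s\Z_2$, where $s=0$ or $1$.}
The form $\omega:=2^{-s}\intf{\ ,\ }\bmod 2$ is alternating and non-zero. Let $L_0\subset L$ be its radical.

If $\omega(x,z)=1$, then every unit is the norm of an element $\alpha+\beta xz$. Indeed, for $s=0$ this norm is a binary form with odd middle coefficient. For $s=1$ and $\alpha=1$ it is $1+2(\varepsilon\beta+2c\beta^2)$, with $\varepsilon$ a unit and $c\in\Z_2$. It follows that $A_{x,z}=A_{x,y,z}$ for every $y$. For any $x,x'\notin L_0$, there is $z$ with $\omega(x,z)=\omega(x',z)=1$. So all the groups $A_{x,z}$ with $\omega(x,z)=1$ are equal to one group $A$, and $A$ contains the class of $[\alpha,x,y]$ whenever $x\notin L_0$ or $y\notin L_0$.

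Suppose that $x,y\in L_0$. If $x$ is not odd, then (ii) with any $z\notin L_0$ shows that the class lies in $A$. If $x$ is odd, then $s=0$, and there is an odd vector $z\notin L_0$. By (i), the rotation has the form $s_xs_e=[0,x,z]\,[0,z,e]$, so its class again lies in $A$. Thus $S/N=A$.

{\it Case 3: $\intf{L,L}\subset 2\Z_2$, and there is an odd vector.}
Here $q\bmod 2$ is linear. By (i), and by (ii) with $z$ odd, every element of $S$ is a product of an even number of reflections in odd vectors. The class of $s_e$ modulo $N$ depends only on $q(e)\bmod 8$, because $s_es_{e'}=[0,e,e']$. So it suffices to find $T$ on which $q$ takes every odd value modulo $8$ that it takes on $L$.

This is clear unless there are vectors $e_1,e_3,e_5,e_7$ with $q(e_i)\equiv i\bmod 8$. Put $b_{ij}:=\intf{e_i,e_j}/2$. If $b_{ij}$ is even, then $q(e_i+2e_j)\equiv i+4\bmod 8$. If this happens with $i\not\equiv j\bmod 4$, we take $T=\Z_2e_i+\Z_2e_j$. Otherwise, replacing $e_5$ by $e_1+2e_5$ and $e_7$ by $e_3+2e_7$ where necessary, we may assume that all $b_{ij}$ are odd.

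Put $d:=e_1+e_3+e_5+e_7$. Then $q(d-e_i)\equiv 2-i\equiv i\bmod 4$. If $q(d-e_i)\equiv i\bmod 8$ for some $i$, let $T$ be generated by the $e_j$ with $j\ne i$. Otherwise $q(d-e_1)\equiv 5$ and $q(d-e_3)\equiv 7\bmod 8$, and we let $T$ be generated by $e_1,e_3,d$.
\end{proof}

A \emph{symbol} is a triple $(\alpha,x,y)$ such that $\alpha+xy$ has unit norm; we call $x$ and $y$ its \emph{vectors}. Let $\widehat S(L)$ be the group generated by all symbols, subject to the following relations: a word is trivial if its image in $S$ is trivial and all its vectors lie in a subspace of dimension $\le 5$.

\begin{proposition}\label{prop:rel2}
The homomorphism $\widehat S(L)\to S(L)$ is an isomorphism.
\end{proposition}

\begin{proof}
It is surjective by Lemma~\ref{lem:local}. We prove injectivity by induction on the rank, and may assume $\rank L\ge 6$. Let $h_k\cdots h_1$ be a word in the symbols and their inverses that is trivial in $S$, where $k\ge 2$. Take a regular vector $v$ and put $w_i:=h_i\cdots h_1v$. Since $w_k=w_0$, we read the indices modulo $k$.

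The orbit $Sv$ is open in the quadric $q=q(v)$. So there is $u\in Sv$ with $\intf{u-w_i,u}\ne 0$ for all $i$. Let $H\subset\widehat S(L)$ be generated by the symbols with vectors in $u\sperp$. By induction, $H$ maps injectively to $S$.

By Lemma~\ref{lem:local}\,(1) and~\eqref{eq:move}, the triple $t_i:=(\intf{y_i,w_i},\,u-w_i,\,y_i)$ is a symbol that maps $w_i$ to $u$, for all $y_i$ in a non-empty open subset of $L$. Let $P'_i$ be the span of $u-w_i$ and the two vectors of $h_i$. It contains $u-w_{i-1}$. Put
\[
P_i:=P'_i+\Q_2y_{i-1}+\Q_2y_i.
\]
Then $\dim P_i\le 5$, and $P_i$ contains all vectors of the word $t_ih_it_{i-1}\inv$.

The space $P'_i\cap u\sperp$ has dimension $\le 2$. We obtain $P_i\cap u\sperp$ from it by adding the projections of $y_{i-1}$ and $y_i$ to $u\sperp$ along $u-w_i$. Since $u\sperp$ is non-degenerate of dimension $\ge 5$, the space $P_i\cap u\sperp$ is non-degenerate for general $y_{i-1}$ and $y_i$. We choose the $y_i$ so that this holds for all $i$.

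The image of $t_ih_it_{i-1}\inv$ in $S$ fixes $u$, so it lies in $S(L\cap P_i\cap u\sperp)$. By Lemma~\ref{lem:local}\,(2), it is a product of elementary rotations with vectors in $P_i\cap u\sperp$. This equality is a defining relation of $\widehat S(L)$, and hence $t_ih_it_{i-1}\inv\in H$. Multiplying, we find $t_0h_k\cdots h_1t_0\inv\in H$. Its image in $S$ is trivial, so the word is trivial.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:lattice}}\label{subsec:lattice}
We return to a hyperbolic $\Z$-lattice $L$, and put $G:=G(L)$, $\Gamma:=\Gamma(L)$ and $S:=S(L_2)$. We say that two elements of $S$ are \emph{congruent} if they agree modulo $S(L_2,8)$. By~\eqref{eq:spinor}, we have $G\subset S'(L_2)$. We also have $\Gamma=G\cap S(L_2,8)$.

{\it Generators.}
We may assume $\rank L\ge 3$. Let $g\in G$. By Proposition~\ref{prop:gen2}, $g$ is a product of elementary rotations $[\alpha,x,y]\in S'(L_2)$. Up to congruence, we can take $x,y\in L$. Then each factor lies in $S'(M_2)$ for some $M\in\HHH_3(L)$ of rank $3$. By Theorem~\ref{thm:SA}, it is congruent to an element of $G(M)$, which is a rotation. Thus $g$ is a product of rotations in $G$ and of an element of $\Gamma$. Theorem~\ref{thm:connected}\,(1) and Lemma~\ref{lem:two} now show that $G$ is generated by hyperbolic rotations.

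{\it Reduction of the relations to the prime $2$.}
We may assume $\rank L\ge 9$. Let $\widehat G$ be the amalgam of the $G(M)$ with $M\in\HHH_8(L)$. As in the proof of Corollary~\ref{cor:five}, each rotation $h\in G$ has a well-defined image $\hat h\in\widehat G$. These images generate $\widehat G$, by the first part applied to each $M$. The map $\widehat G\to G$ is surjective.

Corollary~\ref{cor:five}\,(1) gives a homomorphism $\iota\colon\Gamma\to\widehat G$ that lifts the inclusion $\Gamma\subset G$. It satisfies $\iota(h)=\hat h$ for rotations $h$, and so agrees with the canonical map on every $\Gamma(M)$ with $M\in\HHH_8(L)$. Any two rotations lie in a common $G(M)$ with $M\in\HHH_5(L)$. Hence $\iota(\Gamma)$ is normal in $\widehat G$. We put $F:=\widehat G/\iota(\Gamma)$. It suffices to construct a left inverse of the natural homomorphism
\begin{equation}\label{eq:F}
F\to S'(L_2)/S(L_2,8).
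\end{equation}

{\it Construction of the left inverse.}
Put $\Theta:=\theta(S)$. Take three generators of the module $T$ in Proposition~\ref{prop:gen2}. We approximate them modulo $8$ by independent vectors of $L$, one of which is positive. This gives $K\in\HHH_3(L)$ of rank $3$ with $\theta(S(K_2))=\Theta$. For each $\vartheta\in\Theta$, we fix $t_\vartheta\in S(K_2)$ of spinor norm $\vartheta$, with $t_1=1$.

Suppose that $M\in\HHH_8(L)$ contains $K$. By Theorem~\ref{thm:SA}, an element of $S'(M_2)\,S(L_2,8)$ is congruent to an element of $G(M)$, which is unique modulo $\Gamma(M)$. This defines homomorphisms
\[
\varphi_M\colon S'(M_2)\,S(L_2,8)\to F,
\]
which are trivial on $S(L_2,8)$ and compatible with inclusions of the $M$.

Let $h$ be a symbol of $L_2$, and let $\vartheta\in\Theta$. We approximate the two vectors of $h$ modulo $8$ by vectors of $L$, and let $M$ be the primitive sublattice spanned by them and $K$. We put
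\[
\kappa(h,\vartheta):=\varphi_M\bigl(t_{\theta(h)\vartheta}\inv\,h\,t_\vartheta\bigr)\in F.
\]
Two choices of $M$ span a lattice of rank $\le 3+2+2$, so $\kappa(h,\vartheta)$ does not depend on the choice. We let $h$ act on the set $\Theta\times F$ by the permutation
\[
(\vartheta,f)\mapsto\bigl(\theta(h)\vartheta,\ \kappa(h,\vartheta)f\bigr).
\]

Consider a defining relation of $\widehat S(L_2)$, with vectors in a subspace $P$ of dimension $\le 5$. We approximate a basis of $L_2\cap P$ modulo $8$ by vectors of $L$. Together with $K$, they span a primitive sublattice $M$ of rank at most $5+3=8$. For the symbols in the relation, all the values of $\kappa$ are computed by the single homomorphism $\varphi_M$. The factors $t_\vartheta$ cancel in the product, so the relation acts trivially. By Proposition~\ref{prop:rel2}, we obtain an action of $S$ on $\Theta\times F$.

This action commutes with right multiplication on $F$, and $S'(L_2)$ preserves $\{1\}\times F$. So $S'(L_2)$ acts there through a homomorphism $\varphi\colon S'(L_2)\to F$. By Lemma~\ref{lem:local}\,(3), $\varphi$ is trivial on $S(L_2,8)$. By Lemma~\ref{lem:local}\,(2), it agrees with $\varphi_M$ on $S'(M_2)$. In particular, it sends each rotation $h\in G$ to the class of $\hat h$. These classes generate $F$, so $\varphi$ induces a left inverse of~\eqref{eq:F}.
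\qed

\subsection{Proof of Theorem~\ref{thm:K3} and Corollary~\ref{cor:Enriques}}\label{subsec:K3}
By Theorem~\ref{thm:lattice}, the amalgam of the groups $G(M)/W^+(M)$ with $M\in\HHH_8(S_X)$ is the quotient of $G(S_X)$ by the normal closure of the subgroups $W^+(M)$. The normal subgroup $W^+(S_X)$ contains all of these. It is generated by the products $s_es_{e'}$ of two reflections in $(-2)$-vectors, and each such product lies in $W^+(M)$ for some $M\in\HHH_3(S_X)$. Hence the amalgam is $\Aut^+(X)$. A hyperbolic rotation lies in $G(M)$ for some $M\in\HHH_2(S_X)$, which gives the assertion on generators.

For a generic Enriques surface $Y$, the theorem of Barth and Peters~\cite{BP} says that $\Aut(Y)$ consists of the isometries of $S_Y$ that preserve the positive cone and are trivial modulo $2$. The last condition defines $\tO(S_Y(2))$. The form $q$ takes only even values on $S_Y(2)$, so these isometries have determinant $1$ by Lemma~\ref{lem:local}\,(2). Thus $\Aut(Y)=G(S_Y(2))$, and Theorem~\ref{thm:lattice} applies.
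\qed

\begin{remark}\label{rem:limit}
We explain why the homomorphism $\Aut^+(X_M)\to\Aut^+(X)$ is a passage to the limit. Let $f\in\Aut^+(X_M)$ have image $g$. On $H^2(X,\Z)$ we have $f_*=wg_*$, where $w$ is a product of reflections in classes of smooth rational curves on $X$. The automorphism $g$ acts on the Kuranishi family of $X$. The reflection in a curve $C$ acts on this family by an elementary modification~\cite{BR}, which is bimeromorphic and is the identity on $X\setminus C$.

The composite of these maps acts on the base by $f_*$. It therefore fixes every point at which $M$ remains algebraic. Over this locus we obtain a bimeromorphic automorphism of the family. It induces $g$ on $X$ and, by the Torelli theorem, $f$ on $X_M$.
\end{remark}

\end{document}
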